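\documentclass[11pt,a4paper]{article}
\usepackage{amsfonts,amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}
\newtheorem*{problem}{Problem}

\newcommand{\R}{\mathbb R}
\newcommand{\haus}{\mathcal H}
\newcommand{\Cl}{\mathcal C}
\newcommand{\Dir}{\mathcal D}
\newcommand{\Cur}{\mathcal R}
\newcommand{\eps}{\varepsilon}
\newcommand{\di}{\mathrm d}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diver}{\operatorname{div}}
\newcommand{\sing}{\operatorname{sing}}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}

\begin{document}

\title{\textbf{On the removable singularities of minimal hypersurfaces}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
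Let $E$ be a relatively closed subset of an open set $\Omega\subseteq\R^n$ with $\haus^{n-2}(E)=0$. We prove that every stationary $(n-1)$-varifold in $\Omega\setminus E$ has locally finite mass in $\Omega$ and is stationary there. This solves, for Euclidean hypersurfaces of every dimension, the problem of extending Shiffman's theorem to minimal varieties, which goes back to Harvey and Lawson. The hypothesis on $E$ is sharp, and the result persists for bounded mean curvature. As an application, the limit set of a complete hypersurface with bounded mean curvature has positive $\haus^{n-2}$-measure near each of its points. The proof combines the covering method of Bessa, Jorge and Mari with the $2$-Hessian equation and Witten's spinor identity.
\end{abstract}

\section{Introduction}

Extension theorems for minimal varieties have their model in complex analysis. B. Shiffman \cite{shiffman} proved that a complex analytic set of pure real dimension $m$, defined outside a closed set $E$ with $\haus^{m-1}(E)=0$, has analytic closure. No bound on the volume near $E$ is assumed: finite volume is part of the conclusion. In 1975, R. Harvey and H.B. Lawson \cite{HL} took up the corresponding question for minimal varieties. In the language of varifolds it reads as follows.

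\begin{problem}
Let $E\subset\Omega$ be relatively closed with $\haus^{m-1}(E)=0$, and let $V$ be a stationary $m$-varifold in $\Omega\setminus E$. Does $V$ have locally finite mass in $\Omega$, and is it stationary in $\Omega$?
\end{problem}

Positive answers are known when $E$ is smaller, or when the multiplicity of $V$ is controlled in advance:
\begin{itemize}
\item[$(i)$] Riesz kernels of order $m-2$ are subharmonic on every minimal $m$-submanifold, and their sums take care of sets of dimension less than $m-2$. See \cite{HL} and, for the potential theory, \cite{HL2};
\item[$(ii)$] $\haus^{m-1}$-null sets are removable for solutions of the minimal surface equation. This is due to J.C.C. Nitsche \cite{nitsche} and E. De Giorgi--G. Stampacchia \cite{DGS} for compact sets, and to L. Simon \cite{simon77} for closed ones;
\item[$(iii)$] if the ratios $r^{-m}\|V\|(B_r(x))$ are known to be bounded near $E$, a cut-off argument gives stationarity. This covers Lipschitz graphs in any codimension, see B. Dimler \cite{dimler}.
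\end{itemize}
Two related theories start from a control on the first variation:
\begin{itemize}
\item[$(iv)$] N. Wickramasekera \cite{wick} proved optimal regularity for stable minimal hypersurfaces with $\haus^{m-1}$-null singular set, assuming that they have finite volume and are stationary across that set;
\item[$(v)$] B. White \cite{white} showed that the set where the areas of a sequence of minimal varieties blow up satisfies a maximum principle, assuming that their boundary measures stay bounded.
\end{itemize}

The difficulty lies between the dimensions $m-2$ and $m-1$. In that range the monotonicity formula is unavailable at points of $E$, and a priori the number of sheets of $V$ may grow at any rate near $E$. In this paper we solve the problem in codimension one.

\begin{theorem}\label{teo_main}
Let $\Omega\subseteq\R^n$ be open, $n\ge3$, and let $E\subset\Omega$ be relatively closed with $\haus^{n-2}(E)=0$. Every stationary $(n-1)$-varifold in $\Omega\setminus E$ has locally finite mass in $\Omega$ and is stationary in $\Omega$.
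\end{theorem}

\begin{remark}
The varifold need not be rectifiable, and $E$ need not be compact or totally disconnected. In particular, the theorem applies to any minimal hypersurface properly immersed in $\Omega\setminus E$, with no assumption on its topology, orientability or stability.
\end{remark}

\begin{example}
A half-hyperplane is stationary away from its edge, but not across it. The edge has locally finite $\haus^{n-2}$-measure, so ``zero'' cannot be replaced by ``locally finite'' in Theorem \ref{teo_main}.
\end{example}

Our first application removes both a priori assumptions in $(iv)$. For an embedded hypersurface $M\subset\Omega$, let $\sing M$ be the set of points of $\overline M\cap\Omega$ near which $\overline M$ is not a smooth embedded hypersurface. As usual, we agree that $M=(\overline M\cap\Omega)\setminus\sing M$.

\begin{corollary}\label{cor_stable}
Let $M\subset\Omega\subseteq\R^n$ be an embedded, two-sided, stable minimal hypersurface with $\haus^{n-2}(\sing M)=0$. Then $M$ has locally finite volume in $\Omega$. Moreover, $\sing M$ is empty if $n\le7$, and has dimension at most $n-8$ if $n\ge8$.
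\end{corollary}

The second application concerns the Calabi--Yau problem. The limit set $\lim\varphi$ of an immersion $\varphi\colon M\to\R^n$ consists of the limits of $\varphi(p_k)$ along sequences $\{p_k\}$ that diverge in $M$.

\begin{corollary}\label{cor_limit}
Let $\varphi\colon M^{n-1}\to\R^n$ be an isometric immersion of a connected manifold without boundary.
\begin{itemize}
\item[$(a)$] If $M$ is complete and $\varphi$ has bounded mean curvature, then $\haus^{n-2}(\lim\varphi\cap\Omega)>0$ for every open set $\Omega$ that meets $\lim\varphi$.
\item[$(b)$] If $\varphi$ is minimal and bounded, then $\haus^{n-2}(\lim\varphi)>0$, whether or not $M$ is complete.
\end{itemize}
\end{corollary}

\begin{example}
F. Mart\'in and N. Nadirashvili \cite{MN} constructed complete minimal disks in $\R^3$ whose limit sets are Jordan curves of dimension $1$. Their products with $\R^{n-3}$ show that the exponent $n-2$ in $(a)$ is optimal for every $n$. A flat disk shows the same for $(b)$.
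\end{example}

Our starting point is the method by which G.P. Bessa, L.P. Jorge and L. Mari \cite{BJM} prove that bounded immersions with small limit set have discrete spectrum. They cover the limit set by balls, attach to each ball a function which is subharmonic on the submanifold and whose size is a gauge of the radius, and add these functions. The resulting barrier does not depend on how many sheets enter each ball. We use this construction directly to localize the problem (Lemma \ref{lem_touch}). We also use a nonlinear version of it (Lemma \ref{lem_hide}), in which the contributions of the balls are added on the right-hand side of a $2$-Hessian equation.

To extract a mass bound from the second barrier, we observe that a stationary varifold of codimension one formally solves the vacuum Einstein constraint equations over flat space. This allows us to apply E. Witten's positive energy argument \cite{witten}, in a version with boundary as in \cite{GHHP}. In relativistic terms, the barrier hides $E$ inside black holes of arbitrarily small total mass. No result from general relativity is used in the proofs.

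Theorem \ref{teo_main} is the case $h=0$ of Theorem \ref{teo_general}, which allows bounded mean curvature and is stated in Section \ref{sec_main}. The corollaries are proved in Section \ref{sec_last}. We do not treat higher codimension, and we comment on it at the end of that section.

\section{Setting, notation and preliminary facts}

We write $B_r(x)$ for an open ball of $\R^n$, $B_r=B_r(0)$, and $e_1,\dots,e_n$ for the standard basis. Symmetric matrices carry the inner product $\lan A,A'\ran=\tr(AA')$ and its norm $|A|$. Set
$$
T(A)=(\tr A)I-A,\qquad \sigma(A)=\tfrac12\big((\tr A)^2-|A|^2\big),\qquad \Gamma=\{A:\tr A\ge|A|\}.
$$
Thus $\sigma$ is the second elementary symmetric function of the eigenvalues, and $\Gamma$ is a convex cone on which $\sigma\ge0$. For $A,A'\in\Gamma$,
\begin{equation}\label{cone}
\begin{gathered}
0\le T(A)\le2(\tr A)I,\qquad \sigma(A+A')=\sigma(A)+\lan T(A),A'\ran+\sigma(A'),\\
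\lan T(A),A'\ran\ge\tr A\,(\tr A'-|A'|)\ge0 .
\end{gathered}
\end{equation}
For smooth functions $u$ and $f$ we have $\diver T(D^2u)=0$ and $\diver T(fI)=(n-1)\nabla f$.

A \emph{varifold} in an open set $O\subseteq\R^n$ is a Radon measure $V$ on the set of pairs $(x,S)$, where $x\in O$ and $S$ is a hyperplane through the origin. Its projection to $O$ is denoted by $\|V\|$. Let $\pi_S$ be the orthogonal projection onto $S$, and put $\diver_SY=\lan\pi_S,DY\ran$ and $\Delta_Sv=\diver_S\nabla v$. We say that $V$ has mean curvature vector $H$ in $O$ if
$$
\int\diver_SY\,\di V=-\int H\cdot Y\,\di\|V\|\qquad\text{for all }Y\in C^1_c(O,\R^n),
$$
and that $V$ is stationary if $H=0$. A varifold in $\Omega\setminus E$ is regarded as a Borel measure over $\Omega$ by giving zero mass to $E$.

If $\mathbf n_S$ is a unit normal to $S$, then $\mathbf n_S\otimes\mathbf n_S\in\Gamma$ and $T(\mathbf n_S\otimes\mathbf n_S)=\pi_S$. Let $A_V$ be the projection to $O$ of the matrix-valued measure $(\mathbf n_S\otimes\mathbf n_S)V$. It takes values in $\Gamma$, and
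\begin{equation}\label{AV}
\tr A_V=\|V\|,\qquad \diver T(A_V)=H\|V\|\quad\text{in the sense of distributions.}
\end{equation}

We say that a measure $\mu$ on $\R^n$ has \emph{growth} $\Lambda$ if $\mu(B_r(x))\le\Lambda r^{n-1}$ for all balls. Mollification preserves this property. We use three classical facts.
\begin{itemize}
\item[(F1)] If $H$ is bounded and $K\subset O$ is compact, the restriction of $\|V\|$ to $K$ has finite growth. This follows from the monotonicity formula \cite[5.1]{allard}.
\item[(F2)] If $\mu$ has growth $\Lambda$ and $U$ is a bounded open set with smooth boundary, then $\int_U|f|\,\di\mu\le C_U\Lambda\|f\|_{W^{1,1}(U)}$ for all $f\in C^1(\overline U)$. This is the inequality of Meyers and Ziemer \cite{MZ}, combined with an extension operator.
\item[(F3)] If $g$ is smooth and positive on a closed ball, there is a function $u$, smooth up to the boundary and vanishing there, with $D^2u\in\Gamma$ and $\sigma(D^2u)=g$. This is due to Caffarelli, Nirenberg and Spruck \cite{CNS}.
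\end{itemize}

Finally, let $\Cl$ be the real Clifford algebra of $\R^n$, with the convention $v^2=|v|^2$ for vectors $v$. We give it the inner product for which the products $e_{i_1}\cdots e_{i_k}$, $i_1<\dots<i_k$, are orthonormal. Left or right multiplication by a vector is symmetric, and by a bivector it is skew-symmetric. Left and right multiplications commute. For $\psi\in\Cl$ we define
$$
N(\psi)=|\psi|^2,\qquad X(\psi)=\sum_i\lan e_i\psi,\psi\ran e_i\in\R^n,\qquad\text{so that }|X(\psi)|\le N(\psi).
$$
We write $N$ and $X$ when $\psi$ is understood.

\section{The general theorem and its proof}\label{sec_main}

\begin{theorem}\label{teo_general}
Let $\Omega\subseteq\R^n$ be open, $n\ge3$, and let $E\subset\Omega$ be relatively closed with $\haus^{n-2}(E)=0$. Let $V$ be an $(n-1)$-varifold in $\Omega\setminus E$ with mean curvature vector $H$, where $|H|\le h$ for a constant $h$. Then $\|V\|$ is locally finite in $\Omega$, and $V$ has mean curvature vector $H$ in $\Omega$.
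\end{theorem}

The strategy is the following. If the mass is not locally finite, we touch the set where this fails by a mean convex hypersurface and rescale until the hypersurface is almost flat. We cut $V$ off near $E$, mollify $A_V$ and multiply it by a small $\eps$. The cut-off creates a divergence about which nothing is known. We dominate it by adding a matrix field whose size, away from the covering of $E$, does not depend on $V$. A Dirac equation then produces a weight $N$ for which the mass of $V$ is bounded, and $N$ converges to a fixed positive function as $\eps\to0$. A variant of the same estimate gives the first variation.

\subsection*{Two covering lemmas}

The first lemma uses a sum of barriers as in \cite{BJM}. The idea of touching a blow-up set with a mean convex hypersurface comes from \cite{white}.

\begin{lemma}\label{lem_touch}
Let $Z\subset\Omega$ be non-empty and relatively closed with $\haus^{n-2}(Z)=0$, and let $h_0>0$. There are orthonormal coordinates centered at a point of $Z$, a symmetric matrix $P$ with $\tr P-|P|>h_0$, and $c_0>0$ such that
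\begin{equation}\label{touch}
x_n+\tfrac12\,Px\cdot x\le-c_0|x|^2\qquad\text{for all }x\in Z\text{ close to }0.
\end{equation}
\end{lemma}

\begin{proof}
Fix $x_0\in Z$. By Eilenberg's inequality \cite[Theorem 7.7]{mattila}, there is $r>0$ such that $B=B_r(x_0)\Subset\Omega$, $3rh_0\le n-1$, and $Z'=Z\cap\partial B$ has $\haus^{n-3}(Z')=0$.

If $n=3$, then $Z'$ is empty and we set $v_0=0$. If $n\ge4$, cover $Z'$ by finitely many balls $B_{r_j}(x_j)$ with $x_j\in Z'$, $r_j\le r/4$ and $\sum r_j^{n-3}\le\kappa$. Put
$$
R_j=\sqrt{r_j^2+|x-x_j|^2},\qquad v_j=-\int_{R_j}^{3r}t^{2-n}e^{h_0t}\,\di t,\qquad v_0=\sum_jr_j^{n-3}v_j .
$$
On $\overline B$ we have $R_j\le3r$, hence $v_j\le0$. Moreover $\nabla v_j=R_j^{1-n}e^{h_0R_j}(x-x_j)$. With $\tau=|\pi_S(x-x_j)|^2/R_j^2\in[0,1]$,
$$
\Delta_Sv_j=R_j^{1-n}e^{h_0R_j}\big[(n-1)(1-\tau)+h_0R_j\tau\big]\ge h_0R_j^{2-n}e^{h_0R_j}\ge h_0|\nabla v_j| .
$$
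Thus $\Delta_Sv_0\ge h_0|\nabla v_0|$. Since $R_j\le\sqrt2\,r_j$ on $B_{r_j}(x_j)$, we have $v_0\le-c(n)<0$ on $Z'$. On the other hand, $v_0(x_0)\ge-\kappa\int_r^{3r}t^{2-n}e^{h_0t}\di t$.

In both cases, for small $\kappa,\lambda>0$ the function $v=v_0+\lambda|x-x_0|^2$ satisfies
$$
\Delta_Sv>h_0|\nabla v|\ \text{ on }\overline B\text{ for all }S,\qquad v<v(x_0)\ \text{ on }Z'.
$$
These properties survive the addition of a small linear function. Since $\nabla v(Z\cap\overline B)$ has Lebesgue measure zero, we may therefore assume that $\nabla v\ne0$ on $Z\cap\overline B$.

The maximum of $v$ on $Z\cap\overline B$ is attained at a point of $B$, which we take as the origin. Normalize $v$ and the coordinates so that $v(0)=0$ and $\nabla v(0)=e_n$. Then $Q=D^2v(0)$ satisfies $\tr Q-Q_{nn}>h_0$. For $t>0$, the function $v+tv^2/2$ is non-positive on $Z$ near $0$, and its Hessian at $0$ is $Q_t=Q+t\,e_n\otimes e_n$. As $t\to\infty$, $\tr Q_t-|Q_t|\to\tr Q-Q_{nn}$. By Taylor's formula, $P=Q_t-4c_0I$ has the required properties for $t$ large and $c_0$ small.
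\end{proof}

The second lemma provides the nonlinear barrier. Its essential feature is that the bounds \eqref{hide2} do not depend on $L$. The functions $f_j$ in the proof are of the kind used to force horizons in \cite{SY} and to shield regions in \cite{CLZ}.

\begin{lemma}\label{lem_hide}
Let $E_0\subset\overline B_4$ be compact with $\haus^{n-2}(E_0)=0$, and let $0<\kappa\le1$. There are finitely many balls $B_{r_j}(x_j)$, with $x_j\in E_0$ and $\sum r_j^{n-2}\le\kappa$, whose union $O$ contains $E_0$, and a smooth function $\theta\colon\R^n\to[0,1]$, with the following property. For every $L>0$ there is a smooth field $\widehat A\colon\overline B_4\to\Gamma$ such that
\begin{gather}
\sigma(\widehat A)\ge|\diver T(\widehat A)|+L\,\mathbf 1_O,\label{hide1}\\
\int_{B_4}\theta^2\tr\widehat A\le C(n)\sqrt\kappa,\qquad\int_{\R^n}\big(|\nabla\theta|^2+(1-\theta)^2\big)\le C(n)\kappa.\label{hide2}
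\end{gather}
\end{lemma}

\begin{proof}
The covering exists by hypothesis. Let $\theta_j$ be $r_j^{-1}$-Lipschitz with values in $[0,1]$, equal to $0$ on $B_{4r_j}(x_j)$ and to $1$ outside $B_{5r_j}(x_j)$. Let $\theta$ be a mollification of $\min_j\theta_j$ at a scale below $\min_jr_j$. Then $\theta=0$ on each $B_{3r_j}(x_j)$, and the second bound in \eqref{hide2} holds.

Choose a smooth function $a$ on $[0,\infty)$ which equals a positive constant $a_0\le L^{-1/2}$ on $[0,1]$ and satisfies $0\le a'\le1$, $a(2)\ge1/2$. Choose a smooth $b$ with $0\le b\le1$, $|b'|\le2$, $b=1$ on $[0,2]$ and $b=0$ on $[3,\infty)$. Then $p=b/a$ satisfies $|p'|\le p^2+8$. Set
$$
f_j=r_j^{-1}p\big(|x-x_j|/r_j\big),\qquad f=\sum_jf_j,\qquad g_0=8(n-1)\sum_jr_j^{-2}\mathbf 1_{B_{3r_j}(x_j)} .
$$
We have $\theta f=0$, $f^2\ge L$ on $O$, and $(n-1)|\nabla f|\le(n-1)f^2+g_0$.

Take a smooth $g>0$ with $g\ge g_0$ and $\int_{B_4}g\le C\kappa$. Let $u$ be given by (F3) on $B_4$, and put $\widehat A=fI+D^2u$. Since $n\ge3$, \eqref{cone} gives
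$$
\sigma(\widehat A)\ge\tfrac{n(n-1)}2f^2+g\ge f^2+(n-1)|\nabla f|=f^2+|\diver T(\widehat A)|,
$$
which implies \eqref{hide1}. As $T(D^2u)$ is divergence free and $u=0$ on $\partial B_4$,
$$
2\int_{B_4}g=\int_{B_4}\lan T(D^2u),D^2u\ran=\int_{\partial B_4}T(D^2u)\nabla u\cdot\nu=\frac{n-1}4\int_{\partial B_4}(\partial_\nu u)^2 ,
$$
where $\nu$ is the outer normal. Therefore $\int_{B_4}\theta^2\tr\widehat A\le\int_{B_4}\Delta u=\int_{\partial B_4}\partial_\nu u\le C\sqrt\kappa$.
\end{proof}

\begin{remark}
If we solved the equation for each ball separately and added the solutions, the same estimate would give $\sum r_j^{(n-2)/2}$ in place of $(\sum r_j^{n-2})^{1/2}$. This is why we add the right-hand sides.
\end{remark}

\subsection*{The fundamental estimate}

Fix once and for all a smooth convex function $\Phi$ on $[0,\infty)$ with $\Phi=0$ on $[0,1]$, $\Phi'>0$ on $(1,\infty)$ and $\Phi(3)\ge10$. Fix a symmetric matrix $P$ with $\tr P>|P|$. In this subsection and the next, $c$ and $C$ denote positive constants depending only on $n,\Phi,P$, and $\ell>0$ is assumed to be small in terms of the same data. Set
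\begin{gather*}
q(y)=y_n+\frac\ell2\,Py\cdot y,\qquad F(y)=q(y)-\Phi(|y|),\qquad\varpi(y)=\Phi'(|y|),\\
\gamma=\frac\ell4\,(\tr P-|P|),\qquad U_\eta=\{y\in B_3:F(y)>-\eta\}\quad\text{for }0\le\eta\le1 .
\end{gather*}
For small $\ell$ we have $\frac12\le\partial_nq\le|\nabla q|\le\frac32$ on $\overline B_3$. When $\ell=0$, the function $F$ is concave and its maximum is at least $1$. Hence, for small $\ell$, each $U_\eta\Subset B_3$ has smooth boundary, on which $c\le|\nabla F|\le C$. The outer normal is $\nu=-\nabla F/|\nabla F|$. The weight $\varpi$ vanishes on the part of $\partial U_\eta$ in $\overline B_1$, which is a level set of $q$.

Define
$$
\xi=\frac{\nabla q}{|\nabla q|},\qquad A_0=\frac{D^2q}{|\nabla q|},\qquad\omega_i=\tfrac12\,\xi\,\partial_i\xi,\qquad\psi_0=\sqrt{\tfrac12|\nabla q|}\,(1+\xi).
$$
Each $\omega_i$ is a bivector, because $\partial_i\xi\perp\xi$. Given a smooth field $A$ with values in $\Gamma$, we introduce a connection and its Dirac operator on $\Cl$-valued functions:
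$$
\nabla^A_i\psi=\partial_i\psi-\tfrac12\big((A_0+A)e_i\big)\psi-\psi\,\omega_i,\qquad\Dir^A\psi=\sum_ie_i\nabla^A_i\psi .
$$
The last term of $\nabla^A$ is a twist which makes $\psi_0$ parallel for $A=0$; compare \cite{GS}. Indeed,
$$
A_0e_i=\partial_i\xi+(\partial_i\log|\nabla q|)\,\xi,\qquad\xi(1+\xi)=(1+\xi)\xi=1+\xi,\qquad\xi\,\partial_i\xi+\partial_i\xi\,\xi=0,
$$
and these identities give
\begin{equation}\label{parallel}
\nabla^0\psi_0=0,\qquad N(\psi_0)=|\nabla q|,\qquad X(\psi_0)=\nabla q .
\end{equation}
For every smooth $\psi$, differentiation yields
\begin{equation}\label{deriv}
\begin{aligned}
\partial_iN&=\big((A_0+A)X\big)_i+2\lan\psi,\nabla_i^A\psi\ran,\\
\partial_iX_k&=(A_0+A)_{ik}N+2\lan e_k\psi,\nabla^A_i\psi\ran .
\end{aligned}
\end{equation}
In particular,
\begin{equation}\label{divX}
\diver X=\tr(A_0+A)\,N+2\lan\psi,\Dir^A\psi\ran .
\end{equation}

\begin{lemma}\label{lem_fund}
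Let $U=U_\eta$, and let $A\colon\overline U\to\Gamma$ and $\theta\colon\overline U\to[0,1]$ be smooth. There is a smooth $\psi\colon\overline U\to\Cl$ such that
\begin{equation}\label{fund1}
\int_U\tr(A_0+A)\,N\le C
\end{equation}
and
\begin{multline}\label{fund2}
\int_U\Big(|\nabla^A\psi|^2+2\gamma(\tr A)N+\sigma(A)N+\diver T(A)\cdot X\Big)+c\int_{\partial U}\varpi\,|\psi-\theta\psi_0|^2\\
\le C\int_{\partial U}\big(\varpi\,\theta^2\tr A+|\nabla\theta|^2\big).
\end{multline}
\end{lemma}

\begin{proof}
On $\partial U$ write $\psi^\pm=\frac12(1\pm\nu)\psi$ for the components of $\psi$ in the eigenspaces of left multiplication by $\nu$. Then $X\cdot\nu=|\psi^+|^2-|\psi^-|^2$. Left multiplication by a tangent vector interchanges the two eigenspaces, while right multiplications preserve them.

\smallskip
\emph{Step 1: the boundary value problem.} We solve
\begin{equation}\label{bvp}
\Dir^A\psi=0\ \text{ in }U,\qquad\psi^+=\theta\psi_0^+\ \text{ on }\partial U.
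\end{equation}
This is the MIT bag boundary condition. It is elliptic because $\nu$ anticommutes with $\nu\tau$ for every tangent vector $\tau$. Hence the problem is Fredholm, solutions with smooth data are smooth on $\overline U$, and there is a solution for all data if the homogeneous adjoint problem has only the trivial solution; see \cite[Section 7]{BB}.

The formal adjoint of $\Dir^A$ is $-\Dir^A-\tr(A_0+A)$, and the adjoint boundary condition is $\phi^-=0$. For a solution $\phi$ of the adjoint problem, \eqref{divX} gives
$$
\int_{\partial U}|\phi^+|^2=-\int_U\tr(A_0+A)|\phi|^2 .
$$
Since $\tr(A_0+A)>0$, we get $\phi=0$. So \eqref{bvp} has a smooth solution $\psi$. Integrating \eqref{divX} for $\psi$ gives \eqref{fund1}.

\smallskip
\emph{Step 2: Witten's identity.} For smooth $\phi,\phi'$, consider the vector field with components
$$
W^A_i(\phi,\phi')=\sum_{j\ne i}\lan\phi,e_ie_j\nabla^A_j\phi'\ran .
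$$
Write $\partial_i=\nabla^A_i+M_i$ and $a_i=(A_0+A)e_i$. In the computation of $\diver W^A$, the terms containing $M_i$ add up to
$$
\sum_j\sum_{i\ne j}\big\lan\phi,(M_i^*e_ie_j+e_ie_jM_i)\nabla^A_j\phi'\big\ran .
$$
The $\omega_i$ do not contribute, since they act by skew operators commuting with left multiplications. Next, $e_ke_ie_j+e_ie_je_k$ vanishes for $k\in\{i,j\}$ and is antisymmetric in $i,k$ otherwise. As $A_0+A$ is symmetric, the $a_i$ do not contribute either. Therefore
\begin{equation}\label{witten}
\diver W^A(\phi,\phi')=\lan\Dir^A\phi,\Dir^A\phi'\ran-\lan\nabla^A\phi,\nabla^A\phi'\ran+\lan\phi,\Cur^A\phi'\ran,
\end{equation}
where $\Cur^A=\frac12\sum_{i\ne j}e_ie_j[\nabla^A_i,\nabla^A_j]$. The commutator is
$$
[\nabla^A_i,\nabla^A_j]\phi=\Big(\tfrac14[a_i,a_j]-\tfrac12(\partial_ia_j-\partial_ja_i)\Big)\phi+\phi\,\Omega_{ij},
$$
where $\Omega_{ij}=-\frac12[\partial_i\xi,\partial_j\xi]-[\omega_i,\omega_j]$ is a bivector of norm at most $C\ell^2$. We have
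$$
\sum_{i\ne j}e_ie_ja_ia_j=-2\sigma(A_0+A),\qquad\sum_{i\ne j}e_ie_j\,\partial_ia_j=\diver T(A_0+A).
$$
The first formula is checked in a basis of eigenvectors. In the second, the terms with three distinct indices cancel by symmetry. Hence
$$
\Cur^A\phi=-\tfrac12\Big(\sigma(A_0+A)+\diver T(A_0+A)\Big)\phi+\tfrac12\sum_{i\ne j}e_ie_j\,\phi\,\Omega_{ij}.
$$
In particular $\Cur^0$ is symmetric. Its norm is at most $C\ell^2$, since $|A_0|\le C\ell$ and $|DA_0|\le C\ell^2$. By \eqref{parallel}, $\Cur^0\psi_0=0$.

Let $\chi$ be the pointwise projection of $\psi$ onto the orthogonal complement of $\psi_0$. Then $\lan\psi,\Cur^0\psi\ran=\lan\chi,\Cur^0\chi\ran$. By \eqref{cone}, $\lan T(A),A_0\ran\ge\frac83\gamma\tr A$. So \eqref{witten} and \eqref{bvp} give
\begin{multline}\label{step2}
\int_U\Big(2|\nabla^A\psi|^2+\tfrac83\gamma(\tr A)N+\sigma(A)N+\diver T(A)\cdot X\Big)\\
\le C\ell^2\int_U|\chi|^2-2\int_{\partial U}W^A(\psi,\psi)\cdot\nu .
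\end{multline}

\smallskip
\emph{Step 3: the boundary term.} For a symmetric matrix $A'$ we have $\sum_{j\ne i}e_ie_j(A'e_j)=T(A')e_i$. Hence
$$
-2W^A(\psi,\psi)\cdot\nu=T(A)\nu\cdot X-2W^0(\psi,\psi)\cdot\nu .
$$

We begin with the first term. Write $T(A)\nu=t\nu+v$ with $v\perp\nu$. By \eqref{cone}, $0\le t\le2\tr A$ and $|v|^2\le2t\tr A$. Thus
\begin{equation}\label{bd1}
T(A)\nu\cdot X=t\big(|\psi^+|^2-|\psi^-|^2\big)+2\lan v\psi^+,\psi^-\ran\le4(\tr A)\,\theta^2|\psi_0^+|^2 .
\end{equation}
Since $|\nabla q-\nabla F|=\varpi$, we also have
\begin{equation}\label{bd2}
|\psi_0^+|^2=\tfrac14|\nabla q|\,|\xi+\nu|^2\le C\varpi^2 .
\end{equation}

For the second term, let $\{\tau_a\}$ be an orthonormal tangent frame, so that
$$
W^0(\phi,\phi')\cdot\nu=\sum_a\lan\phi,\nu\tau_a\nabla^0_{\tau_a}\phi'\ran .
$$
By \eqref{witten}, the integral of this expression over $\partial U$ is symmetric in $\phi,\phi'$. Put $\psi_1=\psi-\theta\psi_0$, so that $\nu\psi_1=-\psi_1$ on $\partial U$. Let $\nabla^\top\theta$ be the tangential gradient. By \eqref{parallel},
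\begin{align*}
W^0(\theta\psi_0,\theta\psi_0)\cdot\nu&=\theta\lan\psi_0,\nu(\nabla^\top\theta)\psi_0\ran=0,\\
|W^0(\psi_1,\theta\psi_0)\cdot\nu|&=|\lan\psi_1,(\nabla^\top\theta)\psi_0^+\ran|\le C\varpi|\psi_1||\nabla\theta| .
\end{align*}
Differentiating $\nu\psi_1=-\psi_1$ gives $(\partial_{\tau_a}\psi_1)^+=-\frac12(\partial_{\tau_a}\nu)\psi_1$. Since $(\tau_a\psi_1)^-=0$,
$$
\sum_a\lan\psi_1,\nu\tau_a\partial_{\tau_a}\psi_1\ran=-\sum_a\lan\tau_a\psi_1,\partial_{\tau_a}\psi_1\ran=\tfrac12H_\partial|\psi_1|^2,
$$
where $H_\partial=\sum_a\tau_a\cdot\partial_{\tau_a}\nu$. The terms with $\omega_i$ pair opposite eigenspaces and vanish, and $X(\psi_1)=-|\psi_1|^2\nu$. Therefore
$$
2W^0(\psi_1,\psi_1)\cdot\nu=\big(H_\partial+T(A_0)\nu\cdot\nu\big)|\psi_1|^2 .
$$
Now $H_\partial=-T(D^2F)\nu\cdot\nu/|\nabla F|$, whence
$$
H_\partial+T(A_0)\nu\cdot\nu=\frac{T\big(D^2[\Phi(|y|)]\big)\nu\cdot\nu}{|\nabla F|}+\ell\,\big(T(P)\nu\cdot\nu\big)\Big(\frac1{|\nabla q|}-\frac1{|\nabla F|}\Big).
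$$
The Hessian of $\Phi(|y|)$ is non-negative and has $n-1\ge2$ eigenvalues equal to $\varpi/|y|$. Its trace on any hyperplane is thus at least $\varpi/3$. The last term above is bounded by $C\ell\varpi$. So the sum is at least $c\varpi$ for small $\ell$. Together with \eqref{bd1}, \eqref{bd2} and Young's inequality, this gives
\begin{equation}\label{step3}
-2\int_{\partial U}W^A(\psi,\psi)\cdot\nu\le C\int_{\partial U}\big(\varpi\theta^2\tr A+|\nabla\theta|^2\big)-c\int_{\partial U}\varpi|\psi_1|^2 .
\end{equation}

\smallskip
\emph{Step 4: a Poincar\'e inequality for $\chi$.} The function $\psi-\chi$ is a scalar multiple of the $\nabla^0$-parallel function $\psi_0$, and $\chi\perp\psi_0$. Hence
$$
\lan\chi,\nabla^0_n\chi\ran=\lan\chi,\nabla^0_n\psi\ran=\big\lan\chi,\nabla^A_n\psi+\tfrac12(Ae_n)\psi\big\ran .
$$
Using $|\chi|\le|\psi|$, we get
$$
\big|\partial_n|\chi|^2\big|\le2|\chi||\nabla^A\psi|+(\tr A)N+C\ell|\chi|^2 .
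$$
We integrate $\partial_n\big((q+\eta)|\chi|^2\big)$ over $U$. On $\partial U$ we have $|\chi|\le|\psi_1|$, and $0\le q+\eta=\Phi(|y|)\le2\varpi$ by convexity. Since $\partial_nq\ge\frac12$, for small $\ell$ we obtain
\begin{equation}\label{step4}
\int_U|\chi|^2\le C\int_U\big(|\nabla^A\psi|^2+(\tr A)N\big)+C\int_{\partial U}\varpi|\psi_1|^2 .
\end{equation}

Insert \eqref{step3} and \eqref{step4} into \eqref{step2}. The terms coming from \eqref{step4} carry the factor $\ell^2$, whereas $\gamma$ is a fixed positive multiple of $\ell$. They are absorbed for small $\ell$, and \eqref{fund2} follows.
\end{proof}

\subsection*{The estimate for varifolds}

Keep $P$ and a sufficiently small $\ell$ fixed. Let $0<\eta_0\le1$, and let $\rho\in C^\infty_c((0,\eta_0))$ be non-negative with integral $1$. Define
$$
\zeta=\int\rho(\eta)\,\mathbf 1_{U_\eta}\,\di\eta,\qquad\Sigma=\{y:1\le|y|\le3,\ -\eta_0\le F(y)\le0\}.
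$$
On $B_3$ the function $\zeta$ is a smooth function of $F$. Thus $\zeta\in C^\infty_c(B_3)$, and $\zeta=1$ near the origin.

\begin{proposition}\label{prop_key}
Let $E\subset B_5$ be relatively closed with $\haus^{n-2}(E)=0$, and let $V$ be a varifold in $B_5\setminus E$ with $|H|\le\gamma$. Suppose that $\|V\|$ is finite on a neighborhood of $\Sigma$. Let $w\colon B_5\to[0,1]$ be smooth and equal to $1$ near $E_0=E\cap\overline B_4$. Then
\begin{equation}\label{key}
\frac\gamma2\int\zeta w\,\di\|V\|+\int\zeta\,\pi_S\nabla w\cdot\nabla q\,\di V\le C(\sup\rho)\int_\Sigma w\,\di\|V\| .
\end{equation}
\end{proposition}

\begin{proof}
Let $J$ be the restriction to $\overline B_4$ of the vector measure $T(A_V)\nabla w$. Its support is compact and disjoint from $E$, so $|J|$ has finite growth by (F1).

\smallskip
\emph{Step 1: smooth data.} Let $\eps=1/k$ with $k$ large, and apply Lemma \ref{lem_hide} with $\kappa=\eps^4$ to obtain $O$ and $\theta$. For large $k$, the set $O$ misses any given compact set disjoint from $E_0$, in particular the support of $J$. Choose a smooth $\beta\colon\R^n\to[0,1]$ vanishing near $E_0$, such that $1-\beta$ has compact support in $O$. The measure $\beta wA_V$ is finite on $\overline B_4$. By \eqref{AV},
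$$
\diver T(\beta wA_V)=\beta wH\|V\|+J+w\,T(A_V)\nabla\beta\qquad\text{in }B_4 .
$$
Denote by a superscript $s$ the mollification at scale $s$. Take $s<\eps$ so small that the mollification of the last term is supported in $O$, and let $L>0$ be a bound on $\overline B_3$ for that mollification. Let $\widehat A$ be given by Lemma \ref{lem_hide} for this $L$, and set
$$
A=\eps\,(\beta wA_V)^s+\widehat A\qquad\text{on }\overline B_3 .
$$
Then $A$ takes values in $\Gamma$, and $\sigma(A)\ge\sigma(\widehat A)$. By \eqref{hide1}, $|X|\le N$ and $|H|\le\gamma$, every $\psi$ satisfies
\begin{equation}\label{dec}
\sigma(A)N+\diver T(A)\cdot X\ge-\gamma(\tr A)N+\eps J^s\cdot X .
\end{equation}

\smallskip
\emph{Step 2: choice of the domain.} Put
$$
b_k(\eta)=\frac1\eps\int_{\partial U_\eta}\big(\varpi\theta^2\tr A+|\nabla\theta|^2+(1-\theta)^2\big),\qquad b(\eta)=\liminf_{k\to\infty}b_k(\eta).
$$
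Since $\varpi=0$ on $B_1$, the coarea formula and \eqref{hide2} give
$$
\int_0^{\eta_0}b_k(\eta)\,\di\eta\le C\int_\Sigma(\beta w\|V\|)^s+C\eps .
$$
The set $\Sigma$ is compact and $\|V\|$ is finite near it. By Fatou's lemma,
\begin{equation}\label{fatou}
\int_0^{\eta_0}b(\eta)\,\di\eta\le C\int_\Sigma w\,\di\|V\| .
\end{equation}
For almost every $\eta$ we thus have $b(\eta)<\infty$ and $|J|(\partial U_\eta)=0$. Fix such an $\eta$, write $U=U_\eta$, and pass to a subsequence along which $b_k(\eta)\to b(\eta)$. Let $\psi$ be given by Lemma \ref{lem_fund}, and set
$$
\mathcal E_k=\int_U\big(|\nabla^A\psi|^2+\gamma(\tr A)N\big)+c\int_{\partial U}\varpi|\psi-\theta\psi_0|^2 .
$$
By \eqref{fund2} and \eqref{dec},
\begin{equation}\label{energy}
\mathcal E_k+\eps\int_UJ^s\cdot X\le C\eps\,b_k(\eta).
\end{equation}

\smallskip
\emph{Step 3: convergence of $(N,X)$.} Here $C'$ denotes constants independent of $k$. By \eqref{fund1}, $\int_U(1+\tr A)N\le C'$. So \eqref{deriv} yields
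$$
\|(N,X)\|_{W^{1,1}(U)}\le C'\big(1+\sqrt{\mathcal E_k}\big).
$$
By (F2), the same bound holds for $|\int_UJ^s\cdot X|$. Hence \eqref{energy} forces $\mathcal E_k\to0$.

Consider $Z_k=(N-|\nabla q|,\,X-\nabla q)$, a bounded sequence in $W^{1,1}(U)$. By \eqref{deriv} and \eqref{parallel}, there are smooth matrices $\mathcal A_i$, built from $A_0$ alone, such that
$$
\|\partial_iZ_k-\mathcal A_iZ_k\|_{L^1(U)}\le C\int_U\big((\tr A)N+|\psi||\nabla^A\psi|\big)\longrightarrow0 .
$$
Along a further subsequence, $Z_k$ converges in $L^1(U)$, and therefore in $W^{1,1}(U)$. The limit $Z$ solves $\partial_iZ=\mathcal A_iZ$, so it is smooth on $\overline U$.

Since $\mathcal E_k\to0$ and $\int_{\partial U}(1-\theta)^2\le\eps b_k(\eta)\to0$, we have $\psi\to\psi_0$ in $L^2_{\rm loc}(\partial U\setminus\overline B_1)$. By continuity of the trace, $Z=0$ on $\partial U\setminus\overline B_1$. Every component of $U$ has a boundary point outside $\overline B_1$: otherwise $q$ would be constant on its boundary and would have a critical point. By uniqueness for linear ordinary differential equations along paths, $Z\equiv0$. Thus
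\begin{equation}\label{conv}
(N,X)\longrightarrow(|\nabla q|,\nabla q)\qquad\text{in }W^{1,1}(U).
\end{equation}

\smallskip
\emph{Step 4: the limit.} By (F2), \eqref{conv} and $|J|(\partial U)=0$,
$$
\int_UJ^s\cdot X\longrightarrow\int_U\nabla q\cdot\di J .
$$
Let $K\subset U\setminus E$ be compact. For large $k$ we have $\beta=1$ on $K$, so $\tr A\ge\eps(\mathbf 1_Kw\|V\|)^s$. By (F1), (F2) and \eqref{conv},
$$
\liminf_{k\to\infty}\frac1\eps\int_U(\tr A)N\ge\int_Kw\,|\nabla q|\,\di\|V\|\ge\frac12\int_Kw\,\di\|V\| .
$$
Divide \eqref{energy} by $\eps$, let $k\to\infty$, and then let $K$ exhaust $U\setminus E$. We obtain
$$
\frac\gamma2\int_{U_\eta}w\,\di\|V\|+\int_{U_\eta}\nabla q\cdot\di J\le C\,b(\eta).
$$
Integrating against $\rho(\eta)\,\di\eta$ and using \eqref{fatou} gives \eqref{key}.
\end{proof}

\subsection*{Proof of Theorem \ref{teo_general}}

We may assume $h>0$.

\smallskip
\emph{Finite mass.} Let $Z$ be the set of points of $\Omega$ having no neighborhood of finite $\|V\|$-measure. It is a relatively closed subset of $E$. Suppose that $Z\ne\emptyset$, and apply Lemma \ref{lem_touch} with $h_0=4h$ to obtain coordinates $x$, a matrix $P$ and a constant $c_0$.

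Rescale by $x=\ell y$. We take $\ell$ so small that Proposition \ref{prop_key} holds for this $P$, that $\{|y|<5\}\subset\Omega$, and that \eqref{touch} is valid in this ball. In the coordinates $y$, the mean curvature is at most $h\ell\le\gamma$, the origin belongs to $Z$, and
$$
F\le q\le-c_0\ell|y|^2\qquad\text{on }Z\cap B_5 .
$$
Choose $\eta_0<\min\{c_0\ell,1\}$. Then the compact set $\Sigma$ is disjoint from $Z$, so $\|V\|$ is finite on a neighborhood of it. Proposition \ref{prop_key} with $w\equiv1$ gives $\int\zeta\,\di\|V\|<\infty$. Since $\zeta=1$ near the origin, this contradicts $0\in Z$. Hence $\|V\|$ is locally finite in $\Omega$.

\smallskip
\emph{First variation.} For $Y\in C^1_c(\Omega,\R^n)$ we can now define
$$
\mathcal F(Y)=\int\diver_SY\,\di V+\int H\cdot Y\,\di\|V\| .
$$
We know that $\mathcal F(Y)=0$ when the support of $Y$ misses $E$, and we must prove that $\mathcal F=0$. Take $P=I$ and $\eta_0=1$, and fix $\ell$ and $\rho$. Put $Y_0=\zeta\nabla q$. Since $\partial_nq\ge\frac12$, the vector $v=\int_{\R^n}Y_0$ is not zero.

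Suppose first that $B_5\Subset\Omega$ and $h\le\gamma$. Let $w_i\colon B_5\to[0,1]$ be smooth, equal to $1$ near $E\cap\overline B_4$, and tending to $0$ pointwise outside this set. Since $\mathcal F((1-w_i)Y_0)=0$,
$$
\mathcal F(Y_0)=\mathcal F(w_iY_0)=\int\pi_S\nabla w_i\cdot Y_0\,\di V+\int w_i\big(\diver_SY_0+H\cdot Y_0\big)\,\di V .
$$
By \eqref{key}, the first integral on the right is at most $C(\sup\rho)\int_\Sigma w_i\,\di\|V\|$. This bound and the second integral tend to $0$ by dominated convergence. Therefore $\mathcal F(Y_0)\le0$.

By rigid motions and scaling, it follows that $\mathcal F(Y_{a,t,R})\le0$ for
$$
Y_{a,t,R}(x)=R\,Y_0\big(R^{-1}(x-a)/t\big),\qquad R\in O(n),
$$
whenever $B_{5t}(a)\Subset\Omega$ and $ht\le\gamma$. Let $f\in C^\infty_c(\Omega)$ be non-negative. As $t\to0$, the fields $t^{-n}\int f(a)\,Y_{a,t,R}\,\di a$ converge to $fRv$ in $C^1$, with supports in a fixed compact subset of $\Omega$. Hence $\mathcal F(fRv)\le0$ for every $R\in O(n)$. Replacing $R$ by $-R$ gives equality. The fields $fRv$ span $C^\infty_c(\Omega,\R^n)$, so $\mathcal F=0$. \qed

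\section{Applications and open questions}\label{sec_last}

\begin{proof}[Proof of Corollary \ref{cor_stable}]
The hypersurface $M$ is properly embedded in $\Omega\setminus\sing M$, so it defines a stationary integral varifold there. By Theorem \ref{teo_main}, this varifold has locally finite mass and is stationary in $\Omega$. Its regular part is $M$. By \cite{wick}, a stationary integral $(n-1)$-varifold with stable regular part and $\haus^{n-2}$-null singular set has no singular points if $n\le7$, and has a singular set of dimension at most $n-8$ if $n\ge8$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_limit}]
The set $\lim\varphi$ is closed. Let $\Omega$ be open, and suppose that $E=\lim\varphi\cap\Omega$ has $\haus^{n-2}(E)=0$. The restriction of $\varphi$ to $\varphi^{-1}(\Omega\setminus E)$ is proper as a map into $\Omega\setminus E$. It therefore defines a varifold $V$ there, whose mean curvature is bounded by the supremum of that of $\varphi$. Also, $\varphi^{-1}(E)$ has zero volume, because $\varphi$ is an immersion. By Theorem \ref{teo_general}, the preimage of every compact subset of $\Omega$ has finite volume.

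$(a)$ Suppose that $x\in E$. Take $r>0$ with $B_{2r}(x)\Subset\Omega$, and a divergent sequence $\{p_k\}$ with $\varphi(p_k)\in B_r(x)$. By completeness, after passing to a subsequence, the intrinsic balls of radius $r$ centered at the $p_k$ are disjoint. They all lie in $\varphi^{-1}(B_{2r}(x))$. Since the mean curvature is bounded, the Michael--Simon inequality \cite{MS} bounds their volumes from below by a positive constant. Thus $\varphi^{-1}(B_{2r}(x))$ has infinite volume, a contradiction. Hence $E=\emptyset$.

$(b)$ If $\haus^{n-2}(\lim\varphi)=0$, take $\Omega=\R^n$. By Theorem \ref{teo_main}, $V$ is a non-zero stationary varifold with compact support. Testing with a field equal to $x$ near the support gives $(n-1)\|V\|(\R^n)=0$, which is impossible.
\end{proof}

\subsection*{Open problems}

\begin{itemize}
\item[$(1)$] Codimension one enters through the fact that $\pi_S=T(A)$ for some $A\in\Gamma$, which fails for planes of higher codimension. In codimension $k-1$, the analogous role is played by the Newton tensor of the $k$-th elementary symmetric function. The $k$-Hessian equation assigns to a ball of radius $r$ the mass $r^{n-k}=r^{m-1}$, as the problem requires. Is there a substitute for Lemma \ref{lem_fund} when $k\ge3$?
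\item[$(2)$] We have worked in Euclidean space. After rescaling, the curvature of a Riemannian metric has order $\ell^2$, like the terms absorbed in Step 4 of Lemma \ref{lem_fund}. We therefore expect Theorem \ref{teo_general} to hold in Riemannian manifolds, but we have not proved this.
\item[$(3)$] The non-removable set in Example 1 is rectifiable. Are purely $(n-2)$-unrectifiable closed sets of finite $\haus^{n-2}$-measure removable?
\end{itemize}

\end{document}
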